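\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rien}[thm]{}
\newcommand{\R}{\mathbb R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fB}{\mathfrak B}
\newcommand{\hS}{\widehat{\mathfrak S}}
\newcommand{\hT}{\widehat{\mathfrak T}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}

\title{Stein and Weinstein structures have the same homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a conjecture of Cieliebak and Eliashberg: on a compact manifold with boundary, the natural map from Stein domain structures to Weinstein domain structures is a weak homotopy equivalence. They had established this for the structures which share one given function. The passage to arbitrary families uses a reduction to an arc near each critical point, similar to one in Laudenbach's treatment of Cerf's methods. The same reduction gives an \emph{elementary flattening lemma}, which extends the theorem to functions with swallow tails and all higher singularities $A_k$.
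\end{abstract}

\maketitle

\section{Introduction}

A Stein domain carries a symplectic structure of a special kind, called a Weinstein structure. The book \cite{CE} of K.~Cieliebak and Y.~Eliashberg shows that one can go back from the symplectic object to the complex one, and that one can do so along paths. Its Conjecture 1.4 asks for the same with any number of parameters. This note proves that conjecture.

Throughout, $W$ is a compact connected smooth $2n$-manifold with non-empty boundary. Spaces of functions and tensors have the $C^\infty$ topology, and families are continuous for it. The terms of the following statement are recalled right after it.

\begin{thm}\label{main}
The natural map from the space of Stein domain structures on $W$ to the space of Weinstein domain structures on $W$ is a weak homotopy equivalence.
\end{thm}

The one-parameter results of \cite{CE} give a bijection on $\pi_0$ and a surjection on $\pi_1$. I know of no earlier proof of injectivity on $\pi_1$, nor of the statement for the higher homotopy groups.

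\begin{rien}{\bf Functions.}
All functions $\phi:W\to\R$ under consideration have $\partial W$ as their maximal level set, and this level is regular. A critical point is \emph{of type $A_k$}, $k\geq1$, if in suitable coordinates $(y,z)\in\R^{2n-1}\times\R$ centred at it
\begin{equation}\label{Ak}
\phi=c+q(y)+\ep z^{k+1},\qquad \ep=\pm1,
\end{equation}
with $q$ a non-degenerate quadratic form. The types $A_1,A_2,A_3$ are the Morse, birth-death and swallow tail points. Let $\fM_k$ be the space of functions whose critical points all have type $A_l$ with $l\leq k$, and set $\fM_\infty=\bigcup_k\fM_k$. The elements of $\fM_2$ are the \emph{generalized Morse functions}.
\end{rien}

\begin{rien}{\bf Structures.}
A \emph{Weinstein structure} is a pair $(\la,\phi)$, where $\la$ is a 1-form such that $\om=d\la$ is symplectic, and the Liouville field $X$, defined by $\om(X,\cdot)=\la$, is \emph{gradient-like} for $\phi$. This means that
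\begin{equation}\label{grad}
d\phi(X)\geq\delta\,(|X|^2+|d\phi|^2)
\end{equation}
for some metric and some $\delta>0$. A \emph{Stein structure} is a pair $(J,\phi)$, where $J$ is an integrable complex structure and $\phi$ is \emph{$J$-convex}: the form $\om=-d(d\phi\circ J)$ satisfies $\om(v,Jv)>0$ for $v\neq0$. The natural map is $(J,\phi)\mapsto(-d\phi\circ J,\phi)$.

Denote by $\fW_k$ and $\fS_k$ the spaces of Weinstein and Stein structures with $\phi\in\fM_k$. In \cite{CE} the function is a generalized Morse function, so Theorem \ref{main} concerns the map $\fS_2\to\fW_2$. For any space lying over the space of functions, the suffix $(\phi)$ indicates the fibre over $\phi$.
\end{rien}

\begin{rien}{\bf Reparametrizations.}\label{repar}
Constructions of $J$-convex functions usually allow a change of coordinate in the target, and it is convenient to record it. Let $G$ be the group of increasing diffeomorphisms of $\R$, with the compact-open $C^\infty$ topology. It is convex. Set
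$$\hS_k=\{(J,g,\phi)\mid g\in G,\ (J,g\circ\phi)\in\fS_k\}.$$
Such a triple \emph{induces} the Weinstein structure $(-d(g\circ\phi)\circ J,\ \phi)$. The space $\hS_k$ is homeomorphic to $\fS_k\times G$. Hence the inclusion $\fS_k\to\hS_k$ given by $g=\mathrm{Id}$ is a homotopy equivalence.

Say that $\phi\in\fM_\infty$ is \emph{good} if $\hS(\phi)\to\fW(\phi)$ is a weak homotopy equivalence. The following theorem is the only input from complex analysis.
\end{rien}

\begin{thm}{\bf (Cieliebak--Eliashberg \cite[Theorem 1.2]{CE})}\label{CEthm}
Every generalized Morse function is good.\footnote{In \cite{CE} the theorem is written for the map $\fS(\phi)\to\fW(\phi)$. The form given here follows, whether or not that statement is read up to reparametrization of the target. Indeed, for fixed $J$ the set of $g$ making $g\circ\phi$ $J$-convex is convex. So a compact family $(J_u,g_u)$ can be deformed until $g_u$ is one sufficiently convex $g$, independent of $u$; and $\fW(g\circ\phi)=\fW(\phi)$.}
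\end{thm}

Two things stand between this theorem and Theorem \ref{main}. The projections to the space of functions are not fibrations, since a connecting orbit may forbid a crossing of critical values. Moreover, \eqref{grad} is not an open condition, so that even a small deformation of the function has to be followed by a suitable deformation of the Liouville field. We shall obtain the following more precise result.

\begin{thm}\label{general}
{\rm 1)} For $1\leq k\leq\infty$, the map $\fS_k\to\fW_k$ is a weak homotopy equivalence.

{\rm 2)} Let $(K,K')$ be a finite CW pair and $(\la_u,\phi_u)_{u\in K}$ a family in $\fW_\infty$ which is induced, over $K'$, by a family $(J_u,g_u,\phi_u)$. Then $(J_u,g_u)$ extends over $K$ so that $(J_u,g_u,\phi_u)\in\hS_\infty$ and the induced Weinstein family is homotopic to the given one. This homotopy keeps all the functions $\phi_u$ fixed, and it keeps the forms $d\la_u$ fixed for $u\in K'$.
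\end{thm}

There is a reason for going beyond $k=2$. Let $\mathfrak J$ be the space of complex structures on $W$ which admit a $J$-convex function, the function not being part of the data. A generic homotopy between two loops in $\mathfrak J$ meets swallow tails.

\begin{cor}\label{pi1}
The space $\mathfrak J$ has the same components and the same fundamental groups as $\fW_3$, and its second homotopy groups are quotients of those of $\fW_3$.
\end{cor}

Two local steps have a parallel in F.~Laudenbach's proof \cite{La} of the Reidemeister--Singer theorem, which follows J.~Cerf \cite{Ce}. The elementary swallow tail lemma of \cite{La} is proved by placing an arc through the critical points involved, solving a problem in one variable along that arc, and spreading the solution with a bump function. Both Lemma \ref{follow} and Lemma \ref{flat} below have a similar pattern. In the first, the one-variable fact is that every 1-form along an arc is the differential of a function. In the second, it is that $z^{k+1}$ can be exchanged for $z^2$ or $z^3$ without creating critical points.

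Three ideas are borrowed from other works. The description of gradient-like fields by a positive tensor, and its use for perturbing the function of a Weinstein structure, are due to Cieliebak \cite{Ci}; Lemma \ref{tame} is a version of this. The comparison of two spaces through their fibres relies on a lemma of M.~Weiss \cite{We} about Gromov's microfibrations, which was developed further by G.~Raptis \cite{Ra}. The logarithmic cut-off of Section \ref{s3} is the usual one in local flexibility \cite{Gr,BH}.

Theorem \ref{main} is proved in Section \ref{s2}. Section \ref{s3} contains the flattening lemma and two preparatory results. Theorem \ref{general} and its corollary are proved in Section \ref{s4}.

\section{Proof of Theorem \ref{main}}\label{s2}

We begin by forgetting the equation $J^2=-\mathrm{Id}$. Let $E$ be a smooth field of endomorphisms of $TW$. The pair $(E,\phi)$ is said to be \emph{tame} if the form $\om=-d(d\phi\circ E)$ satisfies $\om(v,Ev)>0$ for every $v\neq0$. This is an open condition on $(E,\phi)$, and it implies that $\om$ is symplectic and $E$ is invertible. Let $\fT$ be the space of tame pairs with $\phi\in\fM_\infty$.

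\begin{lemma}\label{tame}
The map $(E,\phi)\mapsto(-d\phi\circ E,\phi)$ sends $\fT$ onto $\fW_\infty$.
\end{lemma}

\begin{proof}
For a tame pair, the Liouville field satisfies $d\phi(Ev)=\om(v,X)$ for all $v$. Hence $|d\phi|\leq C|X|$. Taking $v=E^{-1}X$ gives $d\phi(X)=\om(v,Ev)\geq |X|^2/C$ for a large constant $C$. This proves \eqref{grad}.

Conversely, let $(\la,\phi)\in\fW_\infty$. We look for a bundle map $A:T^*W\to TW$ such that
$$A(d\phi)=X\qquad\text{and}\qquad \xi(A\xi)>0\ \text{ for }\xi\neq0.$$
These conditions are convex, so local solutions suffice. Away from the critical points, add to $X\otimes X/d\phi(X)$ a non-negative symmetric tensor whose kernel is spanned by $d\phi$.

Near a critical point $p$, use the coordinates \eqref{Ak}. By \eqref{grad} we have $|X|\leq C|d\phi|$, so $X(0,z)=O(z^k)$. The components of $X$ therefore belong to the ideal generated by $y_1,\dots,y_{2n-1},z^k$, which is the ideal of the partial derivatives of $\phi$. Thus $X=A(d\phi)$ with $A$ smooth. If $\xi$ is a covector at $p$ whose $dz$-component has the sign of $\ep$, there are points $x_t\to p$ with $d\phi(x_t)=t\xi$, $t\to0^+$. Applying \eqref{grad} at $x_t$ gives $\xi(A(p)\xi)\geq\delta|\xi|^2$. This inequality is even and continuous in $\xi$, so it holds for every $\xi$. Hence $A$ is a solution near $p$.

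Now define $E$ by $\xi(Ev)=\om(v,A\xi)$ for all $\xi$ and $v$. For $\xi=d\phi$ this reads $\la=-d\phi\circ E$. For $\xi=\om(v,\cdot)$ it reads $\om(v,Ev)=\xi(A\xi)$, which is positive when $v\ne0$.
\end{proof}

Let $\fB$ be the vector space of exact 2-forms on $W$. The next lemma says that the symplectic form and the function can be moved independently of each other.

\begin{lemma}{\bf (Following a deformation)}\label{follow}
Let $(E_0,\phi_0)\in\fT$ and $\om_0=-d(d\phi_0\circ E_0)$. On some neighborhood of $(\om_0,\phi_0)$ in $\fB\times\fM_\infty$ there is a continuous map $(\om,\phi)\mapsto E$ such that $(E,\phi)$ is tame and $-d(d\phi\circ E)=\om$.
\end{lemma}

\begin{proof}
Set $\alpha=\om+d(d\phi\circ E_0)$. This exact form vanishes when $(\om,\phi)=(\om_0,\phi_0)$. We shall solve
\begin{equation}\label{solve}
-d(d\phi\circ E')=\alpha
\end{equation}
with $E'$ continuous in $(\alpha,\phi)$ and linear in $\alpha$. Then $E=E_0+E'$ has the right 2-form, and tameness follows from openness.

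Choose a primitive $\beta$ of $\alpha$ depending linearly and continuously on $\alpha$, for instance the primitive of least $L^2$ norm given by Hodge theory. The difficulty is that $\beta$ need not be divisible by $d\phi$ near the critical points.

Let $p$ be a critical point of $\phi_0$, with coordinates $(y,z)$ as in \eqref{Ak}. For $\phi$ close to $\phi_0$, set $w=\partial_y\phi$. Since $q$ is non-degenerate, $(w,z)$ is a chart onto a fixed small box centred at the origin. This chart depends continuously on $\phi$, and its domain contains a fixed neighborhood $U_p$ of $p$. We take the $U_p$ pairwise disjoint. The arc $\{w=0\}$ passes through all critical points of $\phi$ in the chart, however many there are.

Write $\beta=b_0\,dz+\sum_{i\geq1}b_i\,dw_i$ and define
$$h_p(w,z)=\int_0^z b_0(0,t)\,dt+\sum_{i\geq1}w_i\,b_i(0,z).$$
All the coefficients of $\beta-dh_p$ vanish along the arc. Taylor's integral formula gives $\beta-dh_p=\sum_i w_i\beta_i$, with 1-forms $\beta_i$ which are linear in $\beta$ and continuous in $(\beta,\phi)$. As $w_i=d\phi(\partial_{y_i})$, this means
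$$\beta-dh_p=-d\phi\circ E_p,\qquad\text{where } E_p(v)=-\sum_i\beta_i(v)\,\partial_{y_i}.$$

Choose bump functions $\chi_p$ supported in $U_p$ and equal to $1$ on a neighborhood $V_p$ of $p$. Then $\beta'=\beta-\sum_p d(\chi_ph_p)$ is another primitive of $\alpha$, and $\beta'=-d\phi\circ E_p$ on $V_p$. Outside fixed smaller neighborhoods of the points $p$, the function $\phi$ has no critical points if it is close to $\phi_0$. There we have $\beta'=-d\phi\circ E_*$, where $E_*(v)=-\beta'(v)\nabla\phi/|\nabla\phi|^2$ for an auxiliary metric. A fixed partition of unity combines $E_*$ and the $E_p$ into a field $E'$ with $\beta'=-d\phi\circ E'$. This solves \eqref{solve}.
\end{proof}

Let $\fY\subset\fB\times\fM_\infty$ be the set of pairs $(d\la,\phi)$ with $(\la,\phi)\in\fW_\infty$.

\begin{cor}\label{Y}
The set $\fY$ is open in $\fB\times\fM_\infty$. The maps $\fT\to\fY$ and $\fW_\infty\to\fY$ have convex fibres and admit continuous sections. They are therefore homotopy equivalences, and they remain so over every subset of $\fM_\infty$.
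\end{cor}

\begin{proof}
Lemmas \ref{tame} and \ref{follow} give openness, and local sections of both maps near every point of $\fY$. When $\om$ and $\phi$ are fixed, the conditions defining a tame pair are convex in $E$. Likewise $X$ depends linearly on $\la$, and \eqref{grad} is a convex condition on $X$. Since $\fY$ is metrizable, a partition of unity produces global sections. Linear interpolation in the fibres retracts each space onto the image of its section.
\end{proof}

Recall that $\pi:P\to K$ is a \emph{Serre microfibration} if every homotopy $D^m\times[0,1]\to K$ with a given lift at time $0$ has a lift over $D^m\times[0,t_0]$, extending the given one, for some $t_0>0$.

\begin{lemma}{\bf (Weiss \cite[Lemma 2.2]{We})}\label{weiss}
A Serre microfibration whose fibres are weakly contractible is a Serre fibration.
\end{lemma}

In particular, when $K$ is a finite complex, every section of such a map over a subcomplex extends to $K$.

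\begin{prop}{\bf (From one function to a family)}\label{family}
Let $\mathfrak U\subset\fM_\infty$ be any set of good functions. Then $\hS_\infty\to\fW_\infty$ is a weak homotopy equivalence over $\mathfrak U$, and item {\rm 2)} of Theorem \ref{general} holds for families with $\phi_u\in\mathfrak U$.
\end{prop}

\begin{proof}
Let $(K,K')$ be a finite CW pair and $(\om_u,\phi_u)_{u\in K}$ a family in $\fY$ with $\phi_u\in\mathfrak U$. Write
$$\Omega(J,g,u)=-d\bigl(d(g\circ\phi_u)\circ J\bigr).$$
Assume that we are given $(J_u,g_u)\in\hS(\phi_u)$ for $u\in K'$, with $\Omega(J_u,g_u,u)=\om_u$.

Let $P$ be the space of quadruples $(u,J,g,\gamma)$, where $u\in K$, $(J,g)\in\hS(\phi_u)$, and $\gamma:[0,1]\to\fY(\phi_u)$ is a path from $\Omega(J,g,u)$ to $\om_u$. The fibre of $P\to K$ over $u$ is a homotopy fibre of $\hS(\phi_u)\to\fY(\phi_u)$. It is weakly contractible, by Corollary \ref{Y} and because $\phi_u$ is good.

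We check that $P\to K$ is a Serre microfibration. Take a family $(u_x,J_x,g_x,\gamma_x)$ in $P$, $x\in D^m$, and a homotopy $u_{x,t}$ starting from $u_x$. Keep $J_x$ and $g_x$ unchanged, and define paths in $\fB$ by
\begin{align*}
\gamma_{x,t}(s)=\gamma_x(s)&+(1-s)\bigl[\Omega(J_x,g_x,u_{x,t})-\Omega(J_x,g_x,u_x)\bigr]\\
&+s\,\bigl[\om_{u_{x,t}}-\om_{u_x}\bigr].
\end{align*}
They have the required end points, and $\gamma_{x,0}=\gamma_x$. The $J$-convexity of a function is an open condition, the set $\fY$ is open, and $(x,s)$ runs over a compact set. So $(u_{x,t},J_x,g_x,\gamma_{x,t})$ belongs to $P$ for all $x$ and all small $t$.

The data over $K'$, together with constant paths, form a section of $P$ over $K'$. By Lemma \ref{weiss} it extends to a section $(J_u,g_u,\gamma_u)$ over $K$. For $(K,K')=(D^m,\partial D^m)$, $m\geq0$, this says that $\hS_\infty\to\fY$ is a weak homotopy equivalence over $\mathfrak U$. By Corollary \ref{Y}, so is $\hS_\infty\to\fW_\infty$.

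For the last assertion, take $\om_u=d\la_u$ and let $\Lambda$ be a section of $\fW_\infty\to\fY$. Move linearly from the form induced by $(J_u,g_u,\phi_u)$ to $\Lambda(\gamma_u(0),\phi_u)$, follow $\Lambda(\gamma_u(s),\phi_u)$, and then move linearly to $\la_u$. The two linear moves take place in fibres of $\fW_\infty\to\fY$, which are convex. The function never changes, and the 2-form does not change when $u\in K'$.
\end{proof}

\begin{rien}{\bf End of the proof of Theorem \ref{main}.}
By Theorem \ref{CEthm}, Proposition \ref{family} applies to $\mathfrak U=\fM_2$. The natural map is the composite $\fS_2\to\hS_2\to\fW_2$, whose first arrow is a homotopy equivalence by \ref{repar}. \qed
\end{rien}

\section{The elementary flattening lemma and related results}\label{s3}

It remains to show that functions with higher singularities are good. We shall compare a point of type $A_k$ with a point of type $A_1$ or $A_2$. The comparison requires control of the structure at the critical point itself, which is provided by the first two lemmas.

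For a symmetric bilinear form $H$ on $\R^{2n}$ and an endomorphism $E$, set
$$L_{H,E}(v)=H(Ev,Ev)-H(v,E^2v).$$
Let $\cE(H)$ be the open set of those $E$ for which $L_{H,E}$ is positive definite. Let $\cJ(H)\subset\cE(H)$ be the subset where $E^2=-\mathrm{Id}$.

\begin{lemma}\label{linear}
For every $H$, the space $\cE(H)$ deformation retracts onto $\cJ(H)$, and the retraction is smooth.
\end{lemma}

\begin{proof}
An element $E$ of $\cE(H)$ has no real eigenvalue, because $L_{H,E}$ would vanish on an eigenvector. Let $J$ be the real endomorphism whose complexification is $i$ on the generalized eigenspaces of $E$ for the eigenvalues in the upper half-plane, and $-i$ on the others. It depends smoothly on $E$, commutes with $E$, satisfies $J^2=-\mathrm{Id}$, and equals $E$ when $E^2=-\mathrm{Id}$. The eigenvalues of $N=JE$ have negative real parts.

Set $B(v,v')=H(v,v')+H(Jv,Jv')$. Since $B$ is $J$-invariant and $N^2=-E^2$,
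$$B(Nv,Nv)+B(v,N^2v)=L_{H,E}(v)+L_{H,E}(Jv)>0\qquad(v\neq0).$$
Hence the function $t\mapsto B(e^{tN}v,e^{tN}v)$ has positive second derivative. As it tends to $0$ when $t\to+\infty$, it is positive with negative derivative. Thus $B(v,v)>0$ and $B(v,Nv)<0$. Expanding, and using $E=-JN$, we get
$$L_{H,E+sJ}(v)=L_{H,E}(v)-2s\,B(v,Nv)+s^2B(v,v)>0\qquad(s\geq0).$$
Moreover $L_{H,J}(v)=B(v,v)>0$. By homogeneity the segment from $E$ to $J$ lies in $\cE(H)$.
\end{proof}

\begin{rien}{\bf Tameness in a small ball.}\label{ball}
Fix coordinates $x\in\R^{2n}$ centred at a point $p$ and put $r=|x|$. Choose a smooth non-decreasing function $\rho$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $a>0$, set
$$\sigma(r)=\rho(\log r/\log a),\qquad \eta=1/|\log a|.$$
Then $\sigma$ is non-increasing, equals $1$ for $r\leq a^2$, vanishes for $r\geq a$, and satisfies $|r\sigma'|+|r^2\sigma''|=O(\eta)$. In what follows, the constants implied by $O(\cdot)$ do not depend on $a$ and are uniform in the compact families at hand.

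For $\om=-d(df\circ E)$ and constant vectors $v,v'$, we have
$$\om(v,v')=\Hess f(v',Ev)-\Hess f(v,Ev')-df\bigl((\partial_vE)v'-(\partial_{v'}E)v\bigr).$$
Suppose that $df=O(r)$, $E=O(1)$ and $DE=O(1+\eta/r)$ in the ball $\{r\leq a\}$. Then in this ball
\begin{equation}\label{levi}
\om(v,Ev)=L_{\Hess f,E}(v)+O(a+\eta)\,|v|^2 .
\end{equation}
At a critical point of $f$ the error term is absent.
\end{rien}

Let $\hT(\phi)$ be the space of pairs $(E,g)$, $g\in G$, such that $(E,g\circ\phi)$ is tame. It contains $\hS(\phi)$. The map $(E,g)\mapsto(g'(\phi)E,g)$ is a homeomorphism from $\hT(\phi)$ onto $\fT(\phi)\times G$. By Corollary \ref{Y}, the map $\hT(\phi)\to\fW(\phi)$ given by $(E,g)\mapsto-d(g\circ\phi)\circ E$ is then a homotopy equivalence. Consequently, \emph{$\phi$ is good if and only if the inclusion $\hS(\phi)\subset\hT(\phi)$ is a weak homotopy equivalence.}

Let $p$ be a critical point of $\phi$, with value $c$ and Hessian $H$. The Hessian of $g\circ\phi$ at $p$ is $g'(c)H$. So evaluation of $E$ at $p$ defines maps
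\begin{equation}\label{ev}
\hT(\phi)\to\cE(H),\qquad \hS(\phi)\to\cJ(H).
\end{equation}
Their fibres over $j\in\cJ(H)$ are denoted by $\hT_j(\phi)$ and $\hS_j(\phi)$.

\begin{lemma}{\bf (Change at a critical point)}\label{point}
The maps \eqref{ev} are Serre fibrations. Hence $\phi$ is good if and only if $\hS_j(\phi)\subset\hT_j(\phi)$ is a weak homotopy equivalence for every $j\in\cJ(H)$.
\end{lemma}

\begin{proof}
Let $(E_u,g_u)_{u\in D^m}$ be a family in one of the two total spaces, and let $e_{u,t}$ be a homotopy in the base with $e_{u,0}=E_u(p)$. Replace the paths $s\mapsto e_{u,st}$ by smooth paths $e^{u,t}(s)$ in the base, $s\in[0,1]$, which have the same end points, depend continuously on $(u,t)$, and are constant when $t=0$. This is done by convolution and an affine correction of the end points, followed in the case of $\cJ(H)$ by the retraction of Lemma \ref{linear}. The reparametrizations $g_u$ will not be changed. We drop the parameters $(u,t)$ from the notation.

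For the first map, define the lift by
$$\widetilde E=E+e(\sigma(r))-e(0).$$

For the second map, solve $\gamma'=-\frac12\gamma\,e\,e'$ with $\gamma(0)=\mathrm{Id}$. Since $e^2=-\mathrm{Id}$, the matrices $e$ and $e'$ anticommute, and one finds that $\gamma e\gamma^{-1}$ is constant. So $e(s)=\gamma(s)^{-1}e(0)\gamma(s)$. Put $\theta(x)=\gamma(\sigma(r))\,x$. We have $D\theta=\gamma(\sigma(r))+O(\eta)$ and $D^2\theta=O(\eta/r)$. For small $a$, the map $\theta$ is thus a local diffeomorphism of $\R^{2n}$ which is the identity outside the ball $\{r\leq a\}$. Hence it is a diffeomorphism supported in that ball. Define the lift by $\widetilde E=\theta^*E$, which is integrable.

In both cases $\widetilde E(p)=e(1)$, and $\widetilde E=E$ outside the ball or when $t=0$. Inside the ball,
$$\widetilde E=e(\sigma(r))+O(a+\eta),\qquad D\widetilde E=O(1+\eta/r),$$
while $\Hess(g\circ\phi)=g'(c)H+O(a)$. All the values $e(s)$ lie in one compact subset of $\cE(H)$. By \eqref{levi}, the pair $(\widetilde E,g\circ\phi)$ is tame for all $(u,t)$ once $a$ is small enough.

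The last assertion follows from the long exact sequences of the two fibrations, whose bases are equivalent by Lemma \ref{linear}.
\end{proof}

Now suppose that $p$ has type $A_k$ with $k\geq3$, and use the coordinates $x=(y,z)$ of \eqref{Ak}. Take $l=2$ if $k$ is odd and $l=3$ if $k$ is even, so that $k+1-l$ is even and positive. Let $\chi$ be a bump function supported in the chart and equal to $1$ near $p$. For $s\geq0$ set
\begin{equation}\label{unfold}
\phi_s=\phi+s\,\ep\,\chi\,z^l,
\end{equation}
and let $H_s$ be the Hessian of $\phi_s$ at $p$. Near $p$ we have
$$\partial_z\phi_s=\ep z^{l-1}\bigl((k+1)z^{k+1-l}+ls\bigr),$$
which vanishes only for $z=0$. So, for all small $s$, the function $\phi_s$ has the same critical points as $\phi$. When $s>0$, the point $p$ has type $A_{l-1}$.

By openness, a compact family of structures for $\phi$ gives structures for $\phi_s$ when $s$ is small. The following lemma goes in the opposite direction, where openness is of no help.

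\begin{lemma}{\bf (Elementary flattening lemma)}\label{flat}
Let $\tau>0$ and $j$ be such that, for all $s\in[0,\tau]$, the function $\phi_s$ belongs to $\fM_\infty$, has the same critical points as $\phi$, and satisfies $j\in\cJ(H_s)$. Let $\mathcal K$ be a compact set of triples $(s,E,g)$ with $s\in[0,\tau]$ and $(E,g)\in\hT_j(\phi_s)$. Then there is an isotopy $(\theta_s)_{s\in[0,\tau]}$ of $W$, starting from the identity and stationary near $p$ and $\partial W$, such that
$$(\theta_s^*E,\,g)\in\hT_j(\phi)\qquad\text{for every }(s,E,g)\in\mathcal K.$$
\end{lemma}

\begin{proof}
Take $a$ so small that $\chi=1$ on $\{r\leq a\}$, and set
$$f_s=\phi+s\,\ep\,(1-\sigma(r))\,\chi\,z^l .$$
This function equals $\phi$ near $p$, and it equals $\phi_s$ outside the ball. In the ball,
$$f_s=c+q(y)+\ep\bigl(z^{k+1}+\mu(r)z^l\bigr),\qquad \mu=s(1-\sigma).$$
Note that $0\leq\mu\leq\tau$ and $0\leq r\mu'=O(\eta)$. The proof has three steps.

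\medskip\noindent{\sc A) The critical points do not change.}
In the ball,
$$\partial_yf_s=\nabla q(y)+\ep\,\mu'(r)\,z^l\,y/r=\nabla q(y)+O(\eta)|y|.$$
For small $a$ this vanishes only on the arc $\{y=0\}$. Along that arc $r=|z|$, and the derivative of $f_s$ is
$$\ep z^{l-1}\bigl((k+1)z^{k+1-l}+l\mu+r\mu'\bigr).$$
For $z\neq0$ the first term in parentheses is positive and the other two are non-negative. Hence $f_s$ has the same critical points as $\phi$.

\medskip\noindent{\sc B) The pairs remain tame.}
Let $(s,E,g)\in\mathcal K$. Outside the ball nothing has changed. Inside it, $df_s=O(r)$, $E=j+O(a)$ and $DE=O(1)$. The terms of $\Hess f_s$ which involve derivatives of $\sigma$ are $O(\eta)$. Therefore
$$\Hess(g\circ f_s)=g'(c)\,H_{\mu(r)}+O(a+\eta).$$
The forms $L_{H_\mu,j}$, $\mu\in[0,\tau]$, are uniformly positive definite. By \eqref{levi}, $(E,g\circ f_s)$ is tame for all elements of $\mathcal K$ once $a$ is small enough. Fix such an $a$.

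\medskip\noindent{\sc C) Return to $\phi$.}
We use Moser's path method, as in \cite[Lemma 3.1]{La}. By A), the support of $\partial_sf_s$ contains no critical point of $f_s$. So
$$Z_s=-(\partial_sf_s)\,\nabla f_s/|\nabla f_s|^2$$
is a smooth time-dependent vector field which vanishes near $p$ and near $\partial W$. Its flow $\theta_s$ satisfies $f_s\circ\theta_s=f_0=\phi$. Pulling back the tame pair $(E,g\circ f_s)$ by $\theta_s$ gives the tame pair $(\theta_s^*E,g\circ\phi)$, and the value of $E$ at $p$ is unchanged.
\end{proof}

\section{Families with swallow tails}\label{s4}

\begin{rien}{\bf Proof of Theorem \ref{general}.}
By Proposition \ref{family} and \ref{repar}, it is enough to prove that every $\phi\in\fM_\infty$ is good. We argue by induction on the number of critical points of $\phi$ which are neither of type $A_1$ nor of type $A_2$. When there are none, this is Theorem \ref{CEthm}.

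Otherwise let $p$ be such a point, let $H$ be its Hessian and let $j\in\cJ(H)$. By Lemma \ref{point}, we have to show that every map of pairs
$$(D^m,\partial D^m)\to\bigl(\hT_j(\phi),\hS_j(\phi)\bigr),\qquad u\mapsto(E_u,g_u),\qquad m\geq0,$$
can be deformed, as a map of pairs, into $\hS_j(\phi)$.

Consider the functions $\phi_s$ of \eqref{unfold}. Choose $\tau>0$ so small that, for all $s\in[0,\tau]$, the function $\phi_s$ belongs to $\fM_\infty$ and has the same critical points as $\phi$, and $(E_u,g_u)\in\hT(\phi_s)$ for all $u$. Evaluating at $p$ shows that $j\in\cJ(H_s)$ for these $s$.

The function $\phi_\tau$ is good by the induction hypothesis. Lemma \ref{point}, applied now to $\phi_\tau$, yields a homotopy $(E_{u,t},g_{u,t})$ in $\hT_j(\phi_\tau)$ which starts from $(E_u,g_u)$ and lies in $\hS_j(\phi_\tau)$ when $t=1$ or $u\in\partial D^m$.

Apply Lemma \ref{flat} to the compact set formed by all the triples $(s,E_u,g_u)$ and $(\tau,E_{u,t},g_{u,t})$. The required deformation in $\hT_j(\phi)$ consists of
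$$(\theta_s^*E_u,\,g_u),\ \ s\in[0,\tau],\qquad\text{followed by}\qquad(\theta_\tau^*E_{u,t},\,g_{u,t}),\ \ t\in[0,1].$$
The pull-back of an integrable complex structure is integrable. So this deformation keeps $\partial D^m$ in $\hS_j(\phi)$ and ends in $\hS_j(\phi)$. \qed
\end{rien}

\begin{rien}{\bf Proof of Corollary \ref{pi1}.}
Let $\fS_{\rm all}$ be the space of Stein structures $(J,\phi)$ with no condition on the critical points of $\phi$. The projection $\fS_{\rm all}\to\mathfrak J$ has convex fibres, and it has local sections because $J$-convexity is open. As in Corollary \ref{Y}, it is a homotopy equivalence.

The jets of critical points which are not of type $A_1$, $A_2$ or $A_3$ form a stratified set of codimension $2n+3$. By Thom's transversality theorem, a family of functions with at most two parameters can be approximated by a family in the open set $\fM_3$. A close approximation preserves $J$-convexity, and so does the linear homotopy to it. Hence the inclusion $\fS_3\subset\fS_{\rm all}$ is 2-connected. We conclude with Theorem \ref{general} for $k=3$. \qed
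\end{rien}

\begin{rien}{\bf Final comments.}

\noindent 1) Item 2) of Theorem \ref{general} changes the functions only by a reparametrization of the target. Any property of the family which is read on the level sets therefore passes from the Weinstein side to the Stein side. Examples are the order of the critical values and the absence of supernumerary local minima.

\noindent 2) In \cite{CE} it is proposed to derive the conjecture from another one, a homotopy lifting property in which the complex structure stays the same up to diffeomorphism. The proof above avoids that statement and does not establish it: our complex structures vary with the parameter.

\noindent 3) The hypothesis on the singularities is used through the arcs of Lemmas \ref{follow} and \ref{flat}. Critical points whose Hessian has a kernel of dimension at least two are not treated here. This is why Corollary \ref{pi1} gives no isomorphism beyond $\pi_1$. Theorems \ref{main} and \ref{general} hold in all degrees.
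\end{rien}

\end{document}
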